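# Hom-finite triangulated categories without models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field of characteristic 2 we construct a Hom-finite triangulated category with three indecomposable objects that has no dg or topological model. This answers a question of Muro. We construct finite $n$-angulated categories without models for every $n\ge3$. Over $\mathbb C$ we construct a proper triangulated category without a model. All the examples come from a nonlinear trace on square-zero morphisms, which deforms the distinguished triangles and preserves the octahedral axiom.

## 1. Introduction

Chen's Auslander–Iyama correspondence [C2] describes the $d$-Auslander extriangulated categories that are algebraic, meaning that they come from exact dg categories. The correspondences of Muro [Mu] and Jasso–Muro [JM] classify algebraic finite triangulated and $n$-angulated categories over a perfect field. Here a $k$-linear category is *finite* if it is Hom-finite, has split idempotents, and has finitely many indecomposables. These results raise the question whether finiteness already forces algebraicity.

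The best previous results are the following.

* Muro, Schwede and Strickland [MSS] found triangulated categories without models, such as the free $\mathbb Z/4$-modules of finite rank. These are not linear over a field. Bergh, Jasso and Thaule [BJT] gave $n$-angulated analogues.
* Rizzardo and Van den Bergh [RV] found an example linear over a field $k$ of characteristic 0. It contains the derived category of a rational function field, so it is not Hom-finite over $k$.
* Zhang [Zh] found examples over every field. Their finitely generated thick subcategories are all algebraic.
* Muro [Mu, Introduction] asked whether a finite triangulated category over a perfect field can fail to have an enhancement, and whether a finite pretriangulated category can fail the octahedral axiom. The second question was recently answered positively [CI+, DM1].

We answer the first question. Our notion of *model*, given in §4, includes dg enhancements over any ring and embeddings in homotopy categories of stable model categories or stable $\infty$-categories.

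**Theorem A.** *Let $k$ be a field of characteristic 2 and let $n\ge3$. There is a finite $k$-linear $n$-angulated category without a model. For $n=3$ there is such a triangulated category with three indecomposable objects.*

**Theorem B.** *Let $k$ be algebraically closed of characteristic 0. There is a $k$-linear triangulated category without a model that has split idempotents, a classical generator and a Serre functor, and satisfies $\sum_i\dim\operatorname{Hom}(X,\Sigma^iY)<\infty$ for all $X,Y$.*

To my knowledge these are the first Hom-finite triangulated categories over a field that have no model. In each case the same category, with the same suspension, also carries an algebraic structure. So the classifications in [Mu, JM] fail without the hypothesis "algebraic".

The triangulated examples are also not algebraic as extriangulated categories. Otherwise Chen's embedding theorem [C1] would make them extension-closed subcategories of algebraic triangulated categories, and the conflations $X\to0\to\Sigma X$ would make the embedding a triangle functor.

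We use Heller's description of triangulations [He]. Criteria for the octahedral axiom in these terms appear in [HL, DM2]. Proposition 2.1 is such a criterion, and I claim no priority for it when $n=3$. The main new tool is Theorem 3.2. I do not know whether finite examples exist in characteristic different from 2.

## 2. Twisting an $n$-angulation

Let $\mathcal T$ be an essentially small additive category with split idempotents and an automorphism $\Sigma$. We view a sequence $P_{n-1}\to\dots\to P_0\to\Sigma P_{n-1}$ as a *periodic* sequence $(P_i,\partial_i\colon P_i\to P_{i-1})$, with $P_{i+n}=\Sigma^{-1}P_i$ and $\partial_{i+n}=\Sigma^{-1}\partial_i$. Morphisms are periodic chain maps. Up to isomorphism, rotation is the usual shift $P[1]$.

In these terms an *$n$-angulation* [GKO] is a class $\mathcal N$ of periodic complexes satisfying four axioms.

* **(N1)** $\mathcal N$ is closed under isomorphisms, finite sums and summands. It contains the sequences $X\xrightarrow{1}X\to0\to\dots\to\Sigma X$. Every morphism occurs as $\partial_1$ of a member.
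* **(N2)** $P\in\mathcal N$ if and only if $P[1]\in\mathcal N$.
* **(N3)** For $P,P'\in\mathcal N$, every commutative square $(f_1,f_0)$ from $\partial_1$ to $\partial_1'$ extends to a morphism $f\colon P\to P'$.
* **(N4)** The extension can be chosen with $\operatorname{cone}(f)\in\mathcal N$.

A 3-angulation is a triangulation, including the octahedral axiom [Ne, §§1.3–1.4].

Fix an $n$-angulation $\mathcal N$. The category $\mathcal A=\operatorname{mod}\mathcal T$ of finitely presented contravariant functors is abelian and Frobenius. Its projective-injectives are the objects of $\mathcal T$, and members of $\mathcal N$ are acyclic in $\mathcal A$ [GKO, §2]. Underlining denotes morphisms modulo those that factor through projectives.

For an acyclic periodic complex $P$ put $M=ZP=\operatorname{coker}\partial_1$. Let $[P]\in\operatorname{Ext}^n(M,\Sigma^{-1}M)$ be the class of
$$0\to\Sigma^{-1}M\to P_{n-1}\to\dots\to P_0\to M\to0 .$$
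By (N1) and (N3), the classes of the members of $\mathcal N$ define elements $\theta_M$, natural in $M\in\mathcal A$. The map $g\mapsto\theta_Mg$ is an isomorphism $\underline{\operatorname{End}}(M)\to\operatorname{Ext}^n(M,\Sigma^{-1}M)$.

An **exact unit** is a natural automorphism $\zeta$ of the identity of $\underline{\mathcal A}$ with the following property: every short exact sequence $0\to M'\to M\to M''\to0$ has an automorphism representing $(\zeta_{M'},\zeta_M,\zeta_{M''})$. These lifts need not be functorial.

**Proposition 2.1.** *If $\zeta$ is an exact unit, then*
$$\mathcal N_\zeta=\{P\text{ acyclic periodic}:[P]=\theta_{ZP}\,\zeta_{ZP}\}$$
*is an $n$-angulation.*

*Proof.* We begin with two observations.

(a) Suppose a morphism $P\to P'$ of acyclic periodic complexes is a homotopy equivalence of the underlying complexes. Equivalently, it induces a stable isomorphism $ZP\to ZP'$. By naturality of $\theta\zeta$, we have $P\in\mathcal N_\zeta$ if and only if $P'\in\mathcal N_\zeta$.

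(b) Factor $\partial_0$ as $P_0\xrightarrow{\pi}ZP\xrightarrow{\iota}P_{-1}$. For $z\in\operatorname{Aut}(ZP)$, define $P^z$ by replacing $\partial_0$, periodically, with $\iota z^{-1}\pi$. Then $[P^z]=(\Sigma^{-1}z)[P]$. So if $P\in\mathcal N$ and $z$ represents $\zeta$, then $P^z\in\mathcal N_\zeta$.

*(N1).* The last assertion follows from (b). The others are immediate.

*(N2).* Let $P$ be acyclic periodic. Put $M=ZP$ and $M'=\operatorname{im}\partial_1=Z(P[-1])$, and let $\eta$ be the class of $0\to M'\to P_0\to M\to0$. Then
$$[P[-1]]\,\eta=\pm(\Sigma^{-1}\eta)[P],$$
with a sign independent of $P$. Applying this to a member of $\mathcal N$ with the same $\partial_1$ gives $\theta_{M'}\eta=\pm(\Sigma^{-1}\eta)\theta_M$. Exactness of $\zeta$ gives $\zeta_{M'}\eta=\eta\zeta_M$. Composition with $\eta$ and with $\Sigma^{-1}\eta$ are dimension-shifting isomorphisms, so (N2) follows.

*(N3).* The square induces $g\colon M=ZP\to M'=ZP'$. Extend it to maps $f_0,\dots,f_{n-1}$ by projectivity. These induce $g'\colon\Sigma^{-1}M\to\Sigma^{-1}M'$ with
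$$g'[P]=[P']g=(\Sigma^{-1}g)[P].$$
Hence $g'-\Sigma^{-1}g$ extends to a map $P_{n-1}\to\Sigma^{-1}M'\subset P'_{n-1}$. Subtracting this map from $f_{n-1}$ gives a periodic chain map. Since $n\ge3$, the maps $f_0,f_1$ are unchanged.

*(N4).* Choose $\bar P,\bar P'\in\mathcal N$ with the same maps $\partial_1,\partial_1'$ as $P,P'$. Extend the square to $\bar f$ with $C=\operatorname{cone}(\bar f)\in\mathcal N$. Applying $Z$ to $0\to\bar P'\to C\to\bar P[1]\to0$ gives a short exact sequence. Choose an automorphism of it representing $\zeta$, and twist all three complexes as in (b).

We obtain a degreewise split sequence $0\to R'\to C^z\to R[1]\to0$ in $\mathcal N_\zeta$. Thus $C^z$ is the cone of a morphism $g\colon R\to R'$. Only the differentials of $C$ in degrees divisible by $n$ have changed. The maps $\partial_1,\partial_1',f_0,f_1$ occur in its differentials of degrees 1 and 2, so $g$ still extends the given square.

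By (N2) and (N3) there are morphisms $a\colon P\to R$ and $b\colon R'\to P'$ that are identities in degrees 0 and 1. They are homotopy equivalences. So are the natural maps
$$\operatorname{cone}(bga)\leftarrow\operatorname{cone}(ga)\to\operatorname{cone}(g).$$
By (a), the extension $f=bga$ has its cone in $\mathcal N_\zeta$. ∎

## 3. Square-zero traces

Assume now that $\mathcal T$ is $k$-linear and Hom-finite, with a Serre functor $\nu$. Thus there are linear forms $\operatorname{Tr}\colon\operatorname{Hom}(X,\nu X)\to k$ such that
$$\operatorname{Tr}(ba)=\operatorname{Tr}(\nu a\circ b)\qquad(a\colon X\to Y,\ b\colon Y\to\nu X)$$
is a perfect pairing. The functor $\nu$ extends to an exact autoequivalence of $\mathcal A$.

**Definition 3.1.** A *square-zero trace* assigns a scalar $\lambda(\varphi)$ to every $\varphi\colon X\to\nu X$ with $\nu\varphi\circ\varphi=0$, subject to three conditions.

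* **(T1)** $\lambda(\nu t\circ\varphi\circ t^{-1})=\lambda(\varphi)$ for isomorphisms $t$.
* **(T2)** If $\varphi=\begin{pmatrix}\varphi'&*\\0&\varphi''\end{pmatrix}$, then $\lambda(\varphi)=\lambda(\varphi')+\lambda(\varphi'')$.
* **(T3)** $\lambda$ is linear on every subspace $U\subset\operatorname{Hom}(X,\nu X)$ with $\nu U\circ U=0$.

Such a $\lambda$ need not be the restriction of a linear form. It does satisfy
$$\lambda(ba)=\lambda(\nu a\circ b)\quad\text{whenever }\nu(ba)\circ b=0.\tag{1}$$
Indeed, $\begin{pmatrix}ba&b\\0&0\end{pmatrix}$ is then square-zero, and $t=\begin{pmatrix}1&0\\a&1\end{pmatrix}$ conjugates it to $\begin{pmatrix}0&b\\0&\nu a\circ b\end{pmatrix}$.

**Theorem 3.2.** *A square-zero trace $\lambda$ determines a unique natural endomorphism $h$ of the identity of $\underline{\mathcal A}$ such that*
$$\operatorname{Tr}(u\,h_M\,\pi)=\lambda(u\pi)\tag{2}$$
*for every epimorphism $\pi\colon P\to M$ with $P\in\mathcal T$ and every $u\colon M\to\nu P$ with $\nu\pi\circ u=0$.*

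*Suppose also that $\lambda$ vanishes on each square-zero $\varphi\colon X\to\nu X$ with $X$ indecomposable and $\operatorname{im}\varphi$ simple in $\mathcal A$. Then $1+h$ is an exact unit.*

*Proof.* *Duality.* The pairing $\operatorname{Hom}(P,M')\times\operatorname{Hom}(M',\nu P)\to k$ is perfect for every $M'\in\mathcal A$. This holds for projective $M'$, and both sides are exact in $M'$.

Take a presentation $P_1\xrightarrow{\partial}P\xrightarrow{\pi}M\to0$. Every linear form on $\operatorname{Hom}(M,M')$ is then $g\mapsto\operatorname{Tr}(ug\pi)$ for some $u\colon M'\to\nu P$, unique modulo maps factoring through $\nu\partial$. If $g=yx$ factors through a projective, its value is $\operatorname{Tr}(\nu x\circ\nu\pi\circ u\circ y)$. So the form descends to $\underline{\operatorname{Hom}}(M,M')$ exactly when $\nu\pi\circ u=0$. Call such $u$ *admissible*.

*Definition of $h$.* Take $M'=M$. By (T3), $u\mapsto\lambda(u\pi)$ is linear on admissible maps. By (1) it vanishes if $u=\nu\partial\circ u_1$, since $u_1\pi\partial=0$. It is therefore a linear form on $\underline{\operatorname{End}}(M)^*$, and this defines $h_M$.

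*Naturality.* Lift $g\colon M\to M'$ to $\tilde g\colon P\to P'$, and let $u\colon M'\to\nu P$ be admissible. By (1),
$$\operatorname{Tr}(ugh_M\pi)=\lambda(u\pi'\tilde g)=\lambda(\nu\tilde g\circ u\pi')=\operatorname{Tr}(\nu\tilde g\circ uh_{M'}\pi')=\operatorname{Tr}(uh_{M'}g\pi).$$
So $gh_M=h_{M'}g$ stably. The case $g=1$ shows that $h_M$ does not depend on the presentation.

*Lifting to short exact sequences.* Let $0\to M'\xrightarrow{i}M\xrightarrow{p}M''\to0$ be exact. Choose epimorphisms $\pi'\colon P'\to M'$ and $\pi''\colon P''\to M''$, and a compatible $\pi\colon P'\oplus P''\to M$. The endomorphism ring of the sequence is
$$R=\{z\in\operatorname{End}(M):pzi=0\}.$$
Write $z',z''$ for the maps induced by $z\in R$. We claim that $(h_{M'},h_M,h_{M''})$ lies in the image of $R$.

By duality, it suffices to consider admissible $u',u,u''$ with
$$\operatorname{Tr}(uz\pi)=\operatorname{Tr}(u'z'\pi')+\operatorname{Tr}(u''z''\pi'')\qquad(z\in R)\tag{3}$$
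and to prove $\lambda(u\pi)=\lambda(u'\pi')+\lambda(u''\pi'')$.

Extend $u'$ to $e\colon M\to\nu P'$ and put $u_1=\binom{e}{u''p}$. Then (3) also holds with $u_1$ in place of $u$. So the form defined by $u-u_1$ vanishes on $R$. It therefore equals $z\mapsto\operatorname{Tr}(v\,pzi\,\pi')$ for some $v\colon M''\to\nu P'$.

Replace $e$ by $e+vp$. Now $u_1$ and $u$ define the same form on $\operatorname{End}(M)$. Hence $u_1$ is admissible and $\lambda(u_1\pi)=\lambda(u\pi)$. But $u_1\pi$ is upper triangular with diagonal entries $u'\pi'$ and $u''\pi''$. The claim follows from (T2).

*Invertibility.* Let $M$ be indecomposable and not projective. Choose a simple quotient functor $T$, with projective cover $X\to T$. By Serre duality $T$ embeds in $\nu X$, so $T\in\mathcal A$. The map $M\to T$ is stably nonzero, since a lift $M\to X$ would be surjective and hence split.

The hypothesis and (2) give $h_T=0$. By naturality, $h_M$ is a nonunit of the local ring $\underline{\operatorname{End}}(M)$. Thus $1+h$ is invertible. Finally, units lift along surjections of finite-dimensional algebras, so the lift of $1+h$ to $R$ can be chosen invertible. ∎

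Every square-zero $\varphi\colon X\to\nu X$ equals $u\pi$, where $\pi\colon X\to M=\operatorname{coker}(\nu^{-1}\varphi)$ and $u$ is admissible. So $h_M$ determines $\lambda(\varphi)$.

## 4. The constraint imposed by a model

Put $d=n-2$. A **model** of $(\mathcal T,\Sigma,\mathcal N)$ consists of a stable $\infty$-category $\mathcal C$, a fully faithful additive functor $\mathcal T\to h\mathcal C$, and a natural isomorphism $\Sigma\cong[d]$. We require two conditions.

1. $\operatorname{Hom}(X,Y[i])=0$ for $X,Y\in\mathcal T$ whenever $d\nmid i$.
2. Every $P\in\mathcal N$ is spliced from distinguished triangles $Y_i\to P_i\to Y_{i-1}\to Y_i[1]$ for $1\le i\le d$, with $Y_d=P_{d+1}$ and $Y_0=P_0$. Up to a fixed sign, $\partial_0$ is the composite $Y_0\to Y_1[1]\to\dots\to Y_d[d]$.

For $n=3$ this is a fully faithful triangle functor to $h\mathcal C$. In general it covers the standard construction of [GKO] inside any enhanced triangulated category. No $k$-linearity is required.

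For a ring $A$ and a bimodule $N$, write
$$\operatorname{THH}^j(A,N)=\pi_{-j}\operatorname{map}_{A\otimes_{\mathbb S}A^{\mathrm{op}}}(A,N).$$
A class $\kappa\colon A\to N[j]$ gives, for each right module $M$, a class
$$\kappa_M\colon M\to M\otimes^{\mathbf L}_AN[j]\to(M\otimes_AN)[j].$$
The next proposition is a form of the universal Toda bracket [BKS, Sa].

**Proposition 4.1.** *Suppose $\mathcal N$ has a model. Let $G\in\mathcal T$, $A=\operatorname{End}(G)$ and $N=\operatorname{Hom}(G,\Sigma^{-1}G)$. There is $\kappa\in\operatorname{THH}^n(A,N)$ with the following property. If $P\in\mathcal N$ and $P_0,\dots,P_{n-1}\in\operatorname{add}G$, then evaluation at $G$ sends $[P]$ to $\kappa_M$, where $M=(ZP)(G)$.*

Here $(\Sigma^{-1}ZP)(G)=M\otimes_AN$, because $P_0,P_1\in\operatorname{add}G$.

*Proof.* Put $H=\operatorname{Hom}(G,-)$ and $F=\tau_{\ge0}\operatorname{map}(G,-)$. Let $R=FG$, a connective ring spectrum with $\pi_0R=A$. The fibre $J$ of $R\to A$ is $d$-connective, and $\pi_dJ=N$.

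The fibre $I$ of the multiplication $A\otimes_RA\to A$ is therefore $(d+1)$-connective, with $\pi_{d+1}I=N$. Define
$$\kappa\colon A\to I[1]\to N[d+2].$$
Since $M\otimes_RA=M\otimes^{\mathbf L}_A(A\otimes_RA)$, the class $\kappa_M$ is the first $k$-invariant of $M\otimes_RA$. It joins $\pi_0=M$ to $\pi_{d+1}\cong\pi_d(M\otimes_RJ)=M\otimes_AN$.

We now compute $M\otimes_RA$ from $P$. Put $U_i=FY_i$ for $1\le i\le d$, and let
$$U_0=\operatorname{cofib}(U_1\to FP_1),\qquad U_{-1}=\operatorname{cofib}(U_0\to FP_0).$$
For $i\ge2$, the object $Y_i[1]$ is built from $\mathcal T[1],\dots,\mathcal T[d-1]$, so $H(Y_i[1])=0$. We therefore have cofibre sequences
$$U_i\to FP_i\to U_{i-1}\qquad(0\le i\le d).$$
The long exact homotopy sequence shows that $U_{-1}$ is the discrete module $M$.

Apply $-\otimes_RA$, noting that $FP_i\otimes_RA=HP_i$. A map from a nonnegatively graded chain complex of projectives to a module is determined by its component in degree zero. So descending induction on $i$ identifies $M\otimes_RA$ with the complex
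$$HP_{d+1}\to\dots\to HP_0 .$$
Its $k$-invariant is the corresponding Yoneda class, up to a universal sign.

It remains to check that the resulting map $HP_0\otimes_AN\to M\otimes_AN\hookrightarrow HP_{d+1}$ is $\pm H\partial_n$. An element $x\in HP_0\otimes_AN=\pi_dFP_0$ lifts uniquely to $\tilde x\in\pi_dU_0$. Consider the $3\times3$ diagram
$$(U_0\to FP_0\to M)\otimes_R(J\to R\to A).$$
The class in $\pi_{d+1}(M\otimes_RA)$ corresponding to $x$ has boundary $\pm\tilde x\otimes1$ in $\pi_d(U_0\otimes_RA)$. The composite $U_0\to U_1[1]\to\dots\to U_d[d]$ sends $\tilde x$ to $\pm\partial_nx$, by condition 2. After tensoring with $A$, this composite induces the inclusion of the top homology into $HP_{d+1}$. This proves the assertion. All signs are universal and can be absorbed into $\kappa$. ∎

## 5. Proof of Theorem A

Let $\operatorname{char}k=2$. Put $r=n-1\ge2$ and $\ell=2r+1$.

### The algebra

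We use a cyclic quotient of a higher preprojective algebra of type $A$ [IO]. Let $\Delta$ be the set of $v\in\mathbb N^{\mathbb Z/r}$ with coordinate sum $|v|=\ell$. Put $(\rho a)_i=a_{i-1}$. The group $\langle\rho\rangle$ acts freely on $\Delta$, because $\gcd(r,\ell)=1$.

Define a linear category $\mathcal Q$ with object set $\Delta$. The morphisms out of $v$ have basis
$$x^a\colon v\to v-a+\rho a\qquad(0\le a\le v).$$
The composite $x^bx^a$ is $x^{a+b}$ if $a+b\le v$, and is zero otherwise. This is associative: either bracketing of $x^cx^bx^a$ gives $x^{a+b+c}$ if $a+b+c\le v$, and zero otherwise.

Let $A$ be the algebra of the orbit category $\mathcal Q/\rho$. Its basis consists of the orbits $[v,a]$. It is graded by $|a|$, and its degree-zero part is a product of copies of $k$. For $n=3$ it has three vertices and dimension 28.

Define $\operatorname{tr}[v,a]$ to be 1 if $a=v$ and 0 otherwise. For $x^a\colon v\to v'$, the only basis morphism whose composite with it has nonzero trace is $x^{v-a}\colon v'\to\rho v$. The product in the other order is $x^{\rho a}x^{v-a}=x^{v'}$, which also has trace 1. So $A$ is symmetric, and $\operatorname{tr}$ is supported in the **odd** degree $\ell$.

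**Lemma 5.1.** *There is an exact sequence of graded bimodules*
$$\eta\colon\quad0\to N\to C_{n-1}\to\dots\to C_0\to A\to0,$$
*where the $C_i$ are projective and $N$ is $A$ twisted by an automorphism.*

*Proof.* Fix $v\in\Delta$. For $S\subset\mathbb Z/r$, with indicator vector $1_S$, put $v_S=v-1_S+\rho1_S$. Form the Koszul complex
$$K_j=\bigoplus_{|S|=j}\mathcal Q(v_S,-),$$
omitting the terms with $v_S\notin\Delta$. The component from $S$ to $S\setminus\{i\}$ is precomposition with $x^{1_{\{i\}}}$.

In multidegree $a$, the summand indexed by $S$ has the single basis element $x^{a-1_S}$ if $1_S\le a\le v+\rho1_S$, and is zero otherwise. These inequalities say that $0\le a\le v+\mathbf 1$, where $\mathbf 1=(1,\dots,1)$, and that
$$S_-:=\{i:a_{i+1}>v_{i+1}\}\ \subset\ S\ \subset\ S_+:=\{i:a_i>0\}.$$
Each nonzero multidegree part is thus a shifted augmented chain complex of a simplex. It is acyclic unless $S_-=S_+$.

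If $S_-=S_+$, then $i\in S_+$ implies $i+1\in S_+$. So $a=0$ or $a=v+\mathbf 1$. Hence $K$ has one-dimensional homology in degrees 0 and $r$, and no other homology.

Passing to $A$, we find that $\Omega^n$ permutes the simple left modules. By duality it also permutes the simple right modules.

We finish as in [GSS]. Let $N$ be the $n$th syzygy in the minimal graded bimodule resolution of $A$. It is projective on each side. Tensoring it with a simple module, on either side, gives the $n$th syzygy of that module. So $N$ is free of rank one on each side. The left action $A\to\operatorname{End}(N_A)\cong A$ is injective, and hence bijective. ∎

Put $\mathcal T=\operatorname{proj}A$ and $\Sigma^{-1}=-\otimes_AN$. By Amiot [Am, Theorem 8.1] and Lin [Li], a sequence $\eta$ as in Lemma 5.1 defines an $n$-angulation $\mathcal N$ of $\mathcal T$ with $\theta_M=M\otimes_A\eta$. The Serre functor is the identity, and $\operatorname{Tr}\varphi=\sum_i\operatorname{tr}\varphi_{ii}$.

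### The trace

Let $D$ be the Euler derivation, $Da=\deg(a)\,a$. Represent morphisms between sums of indecomposable projectives by matrices, and apply $D$ entrywise. Put
$$q(\varphi)=\operatorname{Tr}(\varphi\,D\varphi),\qquad\lambda(\varphi)=\sqrt{q(\varphi)}.$$
If $k$ is not perfect, $\sqrt{\ }$ means a fixed $k^2$-linear projection $k\to k^2$ followed by the square root. In all cases it is additive, $\sqrt1=1$, and $\sqrt{a^2b}=a\sqrt b$. Taking roots of Frobenius-semilinear forms is the idea behind Külshammer's maps; see [Zi].

We have
$$q(t\varphi t^{-1})=q(\varphi)+\operatorname{Tr}(\varphi[t^{-1}Dt,\varphi])=q(\varphi),$$
which gives (T1). Property (T2) is clear. Property (T3) follows from $q(a\varphi)=a^2q(\varphi)$ and
$$q(\varphi+\psi)=q(\varphi)+q(\psi)+\operatorname{Tr}D(\varphi\psi).$$
An endomorphism of an indecomposable projective with simple image has degree $\ell$, so $q$ vanishes on it. Theorem 3.2 and Proposition 2.1 now give an $n$-angulation $\mathcal N_{1+h}$.

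To see that $h\ne0$, take $v=(r+2,1,\dots,1)$. The elements
$$y=[v,\mathbf 1],\qquad\xi=[v,v-\mathbf 1]$$
are endomorphisms of one indecomposable projective, of degrees $r$ and $r+1$. They satisfy $y^2=\xi^2=0$ and $y\xi=\xi y=[v,v]$. Thus $(y+\xi)^2=0$, while
$$q(y+\xi)=(2r+1)\operatorname{tr}(y\xi)=1.$$

### There is no model

For $t\in k^\times$, let $\gamma_t$ multiply the degree-$j$ parts of $A$ and $N$ by $t^j$. By transport of structure, $\gamma_t$ acts linearly on $\operatorname{THH}^n(A,N)$ and on natural families of classes in $\operatorname{Ext}^n_A(M,M\otimes_AN)$. The map $\kappa\mapsto(\kappa_M)$ is linear and equivariant. The family $\theta$ lies in its image and is invariant.

**Lemma 5.2.** *There are integers $j_1,\dots,j_m$, independent of $k$, such that $\prod_i(\gamma_t-t^{j_i})$ annihilates $\operatorname{THH}^n(A,N)$ for every $t$.*

*Proof.* The bimodule $I=(A\otimes_kA)^*$ is coinduced from the $k\otimes_{\mathbb S}k$-module $k$. Hence
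$$\operatorname{THH}^j(A,I)=\pi_{-j}\operatorname{map}_{k\otimes_{\mathbb S}k}(A,k)=A^*\otimes_k\operatorname{THH}^j(k,k),$$
and $\gamma_t$ acts through $A^*$. The scalar actions through source and target agree because $k\otimes_{\mathbb S}k$ is commutative.

Choose a resolution $N\to I^\bullet$ by finite sums of degree shifts of $I$, defined over $\mathbb F_2$. By dimension shifting, $\operatorname{THH}^n(A,N)$ has a finite equivariant filtration whose factors are subquotients of $\operatorname{THH}^{n-i}(A,I^i)$ for $0\le i\le n$. ∎

Now take $t=s^2$. Then $\operatorname{Tr}(\gamma_t\varphi)=s^{2\ell}\operatorname{Tr}\varphi$, whereas $\lambda(\gamma_t\varphi)=s^\ell\lambda(\varphi)$. By (2), the nonzero family $\theta h$ is an eigenvector of $\gamma_t$ with eigenvalue $s^{\pm\ell}$. The sign depends only on the convention for transport.

Suppose $\mathcal N_{1+h}$ has a model. Proposition 4.1 with $G=A$ shows that $\theta(1+h)$ comes from $\operatorname{THH}^n(A,N)$. Hence so does $\theta h$. By Lemma 5.2, every $s\in k^\times$ then satisfies one of the equations
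$$s^{\pm\ell-2j_i}=1.$$
The exponents are odd, so these equations have boundedly many solutions. This is a contradiction if $k$ is infinite or is a sufficiently large finite field.

If $k$ is a small finite field, carry out the construction over a large finite extension and regard the result as $k$-linear. This proves Theorem A. ∎

## 6. Proof of Theorem B

Let $k$ be algebraically closed of characteristic 0. Put $W=k^3$. Let $E\subset\mathbb P(W)$ be the curve $x^3+y^3+z^3=0$, with origin $[1:-1:0]$.

### The category

Write $D^b(E)=\operatorname{per}R$ for a dg algebra $R$. Let $B=k[\varepsilon]/(\varepsilon^2)$, with $\varepsilon$ in cohomological degree $-1$. Put
$$\mathcal T_0=\operatorname{per}(R\otimes kA_2),\qquad\mathcal T=\operatorname{per}(R\otimes B\otimes kA_2).$$
Objects are morphisms $X=(X_1\to X_2)$ of perfect complexes over $\mathcal O_E$ and over $\mathcal O_E\otimes B$, respectively. On both categories, tensoring with $(kA_2)^*$ is the rotation
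$$\nu X=\bigl(X_2\to\operatorname{cone}(X_1\to X_2)\bigr).$$
We have $R^*\cong R[1]$ and $B^*\cong B[-1]$ as bimodules, so $\nu$ is the Serre functor of $\mathcal T$. The functor $-\otimes_kB\colon\mathcal T_0\to\mathcal T$ and its retraction $-\otimes_Bk$ commute with $\nu$.

With its standard triangulation $\mathcal N$, the category $\mathcal T$ has all the finiteness properties in Theorem B. Twisting does not change the cone of any morphism, so it preserves these properties.

For $X\in\mathcal T$, let $\mathbf HX$ be the long exact sequence of cohomology sheaves of the triangle on $X\otimes_Bk$. Place $\mathcal H^0(X_1\otimes_Bk)$ in degree 0. This is a bounded acyclic complex of coherent sheaves, functorial in $X$. After adjusting signs, rotation gives a natural isomorphism $\mathbf H\nu X\cong(\mathbf HX)[1]$.

### The traces

Let $c\colon E(k)\to(k,+)$ be any homomorphism of abstract groups. Using $K_0(E)\xrightarrow{\det}\operatorname{Pic}E\to E(k)$, regard $c$ as an additive function on coherent sheaves with $c(\mathcal O_p)=c(p)$.

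For an endomorphism $m$ of a coherent sheaf $\mathcal F$, with generalized eigensheaves $\mathcal F_\mu$, put
$$\operatorname{tr}_c(m)=\sum_\mu\mu\,c(\mathcal F_\mu).$$
This is additive on exact sequences and satisfies $\operatorname{tr}_c(ab)=\operatorname{tr}_c(ba)$. It is also linear in $m$. Indeed, if $\mathcal F=\bigoplus\mathcal F_i^{n_i}$ with distinct indecomposables $\mathcal F_i$, it equals $\sum c(\mathcal F_i)\operatorname{tr}(\bar m_i)$, where $(\bar m_i)$ is the image of $m$ in $\prod M_{n_i}(k)$.

A square-zero $\varphi\colon X\to\nu X$ induces a square-zero operator of degree 1 on $V=\mathbf HX$. We also call it $\varphi$; it anticommutes with the differential. Choose a subcomplex $U$ with $\operatorname{im}\varphi\subset U\subset\ker\varphi$. Since $V$ is acyclic, the connecting map $\beta\colon H^i(V/U)\to H^{i+1}(U)$ is invertible. The operator $\varphi$ induces another map $\bar\varphi$ between these sheaves. Define
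$$\lambda_c(\varphi)=\sum_i(-1)^i\operatorname{tr}_c\bigl(\beta^{-1}\bar\varphi\mid H^i(V/U)\bigr).$$

**Lemma 6.1.** *The function $\lambda_c$ is a square-zero trace and satisfies the vanishing hypothesis of Theorem 3.2.*

*Proof.* We first show independence of $U$. Put $U_0=\operatorname{im}\varphi$. Let $a\colon H^i(V/U_0)\to H^i(V/U)$ be the natural map, and let $b$ be the composite
$$H^i(V/U)\xrightarrow{\varphi}H^{i+1}(U_0)\xrightarrow{\beta^{-1}}H^i(V/U_0).$$
The endomorphisms attached to $U_0$ and $U$ are $ba$ and $ab$, so their traces agree.

Property (T1) is clear. For (T3), use one $U$ for the whole subspace, namely the sum of the images of its elements.

For (T2), we have a $\varphi$-stable sequence $0\to V'\to V\to V''\to0$. Use $U$, its intersection $U'$ with $V'$, and its image $U''$ in $V''$. The connecting maps anticommute with both $\beta$ and $\bar\varphi$. So $\beta^{-1}\bar\varphi$ acts on the long exact cohomology sequence of $V'/U'\to V/U\to V''/U''$. Additivity of $\operatorname{tr}_c$ gives (T2).

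Finally, let $X$ be indecomposable and let $\varphi$ have simple image. Then $\varphi a=0$ for every $a\colon Y\to X$ that is not a split epimorphism. We may assume $\mathbf HX\ne0$. For a line bundle $\mathcal L$ of large degree, consider the evaluation map
$$a\colon\mathcal L^{-1}\otimes R\Gamma(E,\mathcal L\otimes X)\to X.$$
Then $\mathbf Ha$ is surjective, and the terms of its source are sums of copies of $\mathcal L^{-1}$. So $a$ splits for at most one such $\mathcal L$. Choosing another $\mathcal L$ gives $\mathbf H\varphi=0$. ∎

We obtain triangulations $\mathcal N_{1+h^c}$ of $\mathcal T$, where $h^c$ depends linearly on $c$.

### A family of morphisms with constant cone

On $E$ put $Q=(W\otimes\mathcal O)/\mathcal O(-1)$ and $L=\Lambda^2Q$. The Euler sequence gives
$$H^0(Q)=W,\qquad H^0(L)=\Lambda^2W,\qquad\operatorname{Hom}(Q,\mathcal O)=0.$$
Serre duality identifies $\operatorname{Ext}^1(L,\mathcal O)$ with $W$, and $\operatorname{Ext}^1(Q,\mathcal O)$ with $\Lambda^2W$. Under these identifications, precomposition with $a\wedge-\colon Q\to L$ is $b\mapsto b\wedge a$.

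If $[a]\notin E$, then $0\to\mathcal O\xrightarrow{a}Q\xrightarrow{a\wedge}L\to0$ is exact and nonsplit. Its class is killed by $a\wedge-$, so it is a nonzero multiple of $a$.

Let $\omega$ be a primitive cube root of unity. The map $g=\operatorname{diag}(1,1,\omega)$ acts on $E$, $Q$ and $L$. Let $a,b\in W$ be eigenvectors with different eigenvalues, with $[a]\notin E$. The commutative square
$$\begin{array}{ccc}\mathcal O&\xrightarrow{\ a\ }&Q\\ {\scriptstyle b}\downarrow\ &&\ \ \downarrow{\scriptstyle -b\wedge}\\ Q&\xrightarrow{\ a\wedge\ }&L\end{array}\tag{4}$$
induces a map $\psi(a,b)\colon L\to\mathcal O[1]$ on horizontal cones. We claim that
$$\psi(a,b)\text{ is a nonzero multiple of }b.\tag{5}$$
The induced morphism of triangles shows that $\psi(a,b)\wedge a$ is a nonzero multiple of $a\wedge b$. Also $g$ only rescales the maps in (4), so $\psi(a,b)$ is an eigenvector. These two facts prove (5).

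Put $e=(0,0,1)$ and $X=(\mathcal O\xrightarrow{e}Q)\in\mathcal T_0$. Let $\mathcal S$ be the set of $s=(x,y,0)\in\overline{\mathbb Q}^3$ with $x^3+y^3\ne0$. For $s\in\mathcal S$, the square (4) with $(a,b)=(e,s)$ is a morphism $\varphi_s\colon X\to\nu X$.

**Lemma 6.2.** *We have $\nu\varphi_s\circ\varphi_s=0$. The isomorphism class of $\operatorname{cone}(\varphi_s)$ is independent of $s$. After passing to $\mathcal T$,*
$$\lambda_c(\varphi_s)=\pm\sum_{\mu^3=x^3+y^3}\mu\,c([x:y:-\mu]).\tag{6}$$

*Proof.* We have $\nu^2X=(L\to\mathcal O[1])$. The two components of $\nu\varphi_s\circ\varphi_s$ are multiples of $s\wedge s=0$; for the second, use (5). Morphisms $X\to\nu^2X$ with both components zero form a natural quotient of
$$\operatorname{Hom}\bigl(X_1,(\nu^2X)_2[-1]\bigr)=\operatorname{End}(X_1)=k.$$
Pullback by $g$ rescales $e$ by $\omega^{\pm1}$ and fixes $s$. Rescaling $X_1$ therefore identifies $(g^*X,g^*\varphi_s)$ with $(X,\omega^{\mp1}\varphi_s)$. The resulting operator on $\operatorname{Hom}(X,\nu^2X)$ multiplies $\nu\varphi_s\circ\varphi_s$ by $\omega^{\mp2}$. It fixes the image of $\operatorname{End}(X_1)$. Hence the composite is zero.

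The cone of $\varphi_s$ is obtained by taking vertical cones in (4). It is the object $\pm\psi(s,e)\colon L\to\mathcal O[1]$. By (5), this morphism is a nonzero multiple of $e$, so the cone is independent of $s$.

Finally, $V=\mathbf HX$ is $\mathcal O\to Q\to L$, with differential $e\wedge-$. On it $\varphi_s$ acts as $\pm s\wedge-$. Take $U=\operatorname{im}\varphi_s$. The only cohomology of $V/U$ is the cokernel of $e\wedge s\colon\mathcal O\to L$. This is the sum of the skyscraper sheaves at the three points $[s-\mu e]\in E$. At such a point $s=\mu e$ in the fibre of $Q$, so $\beta^{-1}\bar\varphi_s$ acts by $\pm\mu$. This gives (6). ∎

### Some twist has no model

Regard $X$ and $\varphi_s$ as lying in $\mathcal T$. Put $M_s=\operatorname{coker}(\nu^{-1}\varphi_s)\in\mathcal A$. By Lemma 6.2, we can choose triangles $P$ with $\partial_1=\nu^{-1}\varphi_s$ whose terms are independent of $s$. Their twists have the same terms.

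Let $G=P_0\oplus P_1\oplus P_2\oplus P_3$, and define $A$ and $N$ as in Proposition 4.1. Evaluation at $G$ is injective on $\operatorname{Ext}^3_{\mathcal A}(M_s,\Sigma^{-1}M_s)$. Indeed, both its source and its target embed in the cokernel of $(\Sigma^{-1}M_s)(P_2)\to(\Sigma^{-1}M_s)(P_3)$.

Let $\mathcal V$ be the image of the map
$$\operatorname{THH}^3(A,N)\to\prod_{s\in\mathcal S}\operatorname{Ext}^3_A\bigl(M_s(G),M_s(G)\otimes_AN\bigr).$$
We claim that $\mathcal V$ is finite-dimensional.

The object $G$ and all the $\varphi_s$ are defined over $\overline{\mathbb Q}$. So $A=A^\circ\otimes_{\overline{\mathbb Q}}k$ with $A^\circ$ finite-dimensional, and each $M_s(G)$ is induced from $A^\circ$. By adjunction, the displayed map factors through
$$\operatorname{THH}^3(A^\circ,N)=\operatorname{HH}^3(A^\circ/\mathbb Q,N)=\operatorname{HH}^3(A^\circ/\overline{\mathbb Q},N).$$
The second equality holds because $\overline{\mathbb Q}\otimes_{\mathbb Q}\overline{\mathbb Q}\to\overline{\mathbb Q}$ is a flat epimorphism. The last space is finite-dimensional over $k$, which proves the claim.

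Let $\Phi(c)$ be the family obtained by evaluating the classes $\theta_{M_s}h^c_{M_s}$ at $G$. The map $\Phi$ is linear. If $\mathcal N_{1+h^c}$ has a model, then Proposition 4.1, applied to it and to $\mathcal N$, gives $\Phi(c)\in\mathcal V$. It remains to show that $\Phi$ has infinite rank.

Restrict to those $c$ with $c(gp)=\omega^{-1}c(p)$. For them, (6) becomes
$$\lambda_c(\varphi_s)=\pm3\mu\,c([x:y:-\mu]).$$
If $\Phi(c)=0$, then every $h^c_{M_s}$ vanishes, and hence so does every $\lambda_c(\varphi_s)$. Then $c$ vanishes on all but finitely many points of $E(\overline{\mathbb Q})$, and therefore on all of them.

The group $E(\overline{\mathbb Q})$ has infinite rank [FJ]. So $E(\overline{\mathbb Q})\otimes\mathbb Q$ is an infinite-dimensional subspace of $E(k)\otimes\mathbb Q$ over the field $\mathbb Q[g]\cong\mathbb Q(\omega)$. The restrictions of our homomorphisms $c$ to $E(\overline{\mathbb Q})$ therefore form an infinite-dimensional $k$-space. Thus $\Phi$ has infinite rank.

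Choose $c$ with $\Phi(c)\notin\mathcal V$. Then $(\mathcal T,\Sigma,\mathcal N_{1+h^c})$ has no model. This proves Theorem B. ∎

## References

* [Am] C. Amiot, *On the structure of triangulated categories with finitely many indecomposables*, Bull. Soc. Math. France 135 (2007).
* [BJT] P. A. Bergh, G. Jasso, M. Thaule, *Higher n-angulations from local rings*, J. London Math. Soc. 93 (2016).
* [BKS] D. Benson, H. Krause, S. Schwede, *Realizability of modules over Tate cohomology*, Trans. Amer. Math. Soc. 356 (2004).
* [C1] Xiaofa Chen, *On exact dg categories*, thesis, 2023.
* [C2] Xiaofa Chen, *Auslander–Iyama correspondence for exact dg categories*, preprint, 2023.
* [CI+] X.-W. Chen, S. O. Ivanov, J. Liu, X.-S. Lu, V. Sosnilo, C. Zhang, *Pretriangulated categories failing (TR4)*, arXiv:2608.09777.
* [DM1] J. Díaz Cabrera, F. Muro, *An exotic finite pretriangulated category over any algebraically closed field*, arXiv:2608.15203.
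* [DM2] J. Díaz Cabrera, F. Muro, *A cohomology operation encoding the octahedral axiom*, arXiv:2610.35232.
* [FJ] G. Frey, M. Jarden, *Approximation theory and the rank of abelian varieties over large algebraic fields*, Proc. London Math. Soc. 28 (1974).
* [GKO] C. Geiss, B. Keller, S. Oppermann, *n-angulated categories*, J. reine angew. Math. 675 (2013).
* [GSS] E. Green, N. Snashall, Ø. Solberg, *The Hochschild cohomology ring of a selfinjective algebra of finite representation type*, Proc. Amer. Math. Soc. 131 (2003).
* [He] A. Heller, *Stable homotopy categories*, Bull. Amer. Math. Soc. 74 (1968).
* [HL] P. He, B. Le, *From pre-triangulation to triangulation: obstructions and exact lifting*, arXiv:2609.08684.
* [IO] O. Iyama, S. Oppermann, *n-representation-finite algebras and n-APR tilting*, Trans. Amer. Math. Soc. 363 (2011).
* [JM] G. Jasso, F. Muro, *The derived Auslander–Iyama correspondence*, with an appendix by B. Keller, arXiv:2208.14413.
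* [Li] Z. Lin, *A general construction of n-angulated categories using periodic injective resolutions*, J. Pure Appl. Algebra 223 (2019).
* [MSS] F. Muro, S. Schwede, N. Strickland, *Triangulated categories without models*, Invent. Math. 170 (2007).
* [Mu] F. Muro, *Enhanced finite triangulated categories*, arXiv:1810.10068.
* [Ne] A. Neeman, *Triangulated Categories*, Ann. of Math. Studies 148, 2001.
* [RV] A. Rizzardo, M. Van den Bergh, *A k-linear triangulated category without a model*, Ann. of Math. 191 (2020).
* [Sa] S. Sagave, *Universal Toda brackets of ring spectra*, Trans. Amer. Math. Soc. 360 (2008).
* [Zh] C. Zhang, *A nontopological triangulated category which is θ-dg enhanced*, arXiv:2610.25198.
* [Zi] A. Zimmermann, *On the use of Külshammer type invariants in representation theory*, arXiv:1010.6240.
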